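\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\Sym}{\mathfrak S}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Plane curve groups are presented by their local relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a problem that goes back to Enriques and Zariski: how far do the singular points of a plane curve $B$ govern the fundamental group of its complement, and hence the covers branched over it? Fulton and Deligne proved that the group is abelian when $B$ has only nodes.

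We prove that for every reduced $B$, with arbitrary singularities, the group is presented by the set of all its meridians, subject only to the relations that hold in the local groups at the singular points.

We deduce that every irreducible cuspidal curve carries an intrinsic vanishing lattice over $\F_2$. Up to radicals, it computes the mod $2$ monodromy of any generic fibration, of any dimension, with that discriminant. For finite maps we obtain that a simply branched cover of degree at least $5$ by a normal surface is determined by its branch curve and its local types; Chisini's conjecture is a special case. We also count the generic covers in the remaining degrees, exhibit an exceptional curve of degree $16$, and extend the uniqueness theorem to odd characteristic.
\end{abstract}

\maketitle

\section{Introduction.}

We study the fundamental group of the complement of a complex plane curve, and the covers and fibrations whose monodromy it carries. We first fix the notation.

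Let $B\subset\PP^2$ be a reduced curve with equation $F=0$, and let $\hat B\subset\C^3$ be the cone over it. Put
$$U=\C^3\setminus\hat B,\qquad \pi=\pi_1(U).$$
As is well known, $\pi$ is also the fundamental group of the complement of $B$ in a general affine chart, and $\pi_1(\PP^2\setminus B)$ is the quotient of $\pi$ by one central element. A \emph{meridian} is the class of a loop that follows a path to a small disc transverse to the smooth locus of $\hat B$, turns once positively around the disc, and comes back. We denote by $T\subset\pi$ the set of \emph{all} meridians. It consists of one conjugacy class for each component of $B$.

For $p\in\PP^2$, let $L_p$ be the fundamental group of the complement of $B$ in a Milnor ball at $p$. Lifting the ball to $\C^3\setminus\{0\}$ and joining it to the base point by a path, we get a \emph{local homomorphism} $\iota:L_p\to\pi$. Changing the path replaces $\iota$ by an arbitrary conjugate.

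\begin{definition}
Take a symbol $[t]$ for every $t\in T$. A \emph{local relation} is a relation
$$[\iota m_1]^{\pm1}\cdots[\iota m_k]^{\pm1}=1,$$
where $\iota:L_p\to\pi$ is a local homomorphism at a singular point of $B$ and the $m_i$ are meridians of $L_p$ with $m_1^{\pm1}\cdots m_k^{\pm1}=1$ in $L_p$.
\end{definition}

The Zariski--van Kampen method presents $\pi$ by relations that involve conjugating words of a global nature, and Zariski's sextics \cite{Za1} show that the types of the singular points do not determine $\pi$. The classical theorems that lead from local to global information concern commutativity or the Alexander module. The group is abelian if $B$ is nodal (Fulton \cite{Fu}, Deligne \cite{De1}), or if $B$ is irreducible with $n$ nodes, $c$ cusps and $(\deg B)^2>2n+6c$ (Nori \cite{No}). The Alexander polynomial of an irreducible curve divides the product of the local ones (Libgober \cite{Li}). Our main result, proved in section 2, describes the relations of the whole group, with no hypothesis on the curve.

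\begin{theorem}\label{main}
For every reduced plane curve,
$$\pi=\la\,[t],\ t\in T\ \mid\ \text{local relations}\,\ra .$$
In other words, a function from $T$ to a group extends to a homomorphism on $\pi$ as soon as its pull-back by each local homomorphism extends to $L_p$.
\end{theorem}

The relations $[s][t][s]^{-1}=[sts^{-1}]$, for arbitrary $s,t\in T$, are not imposed: the theorem says that they follow. The analogous statement for two or more points on a line is false. The position of the singular points enters only through the coincidences in $\pi$ between local meridians.

At a node $L_p=\la a,b\mid ab=ba\ra$ and at an ordinary cusp $L_p=\la a,b\mid aba=bab\ra$, with $a,b$ meridians. We call $(\iota a,\iota b)$ a \emph{node pair}, respectively a \emph{cusp pair}.

\begin{corollary}\label{cuspidal}
If $B$ has only nodes and cusps, then $\pi$ is presented by the generators $[t]$, $t\in T$, and the relations
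$$[s][t]=[t][s]\ \text{ for node pairs }(s,t),\qquad [s][t]=[t][t^{-1}st]\ \text{ for cusp pairs }(s,t).$$
\end{corollary}

The theorem of Fulton and Deligne follows in a few lines (corollary \ref{quotients}). Moreover every quotient of $\pi$, hence every monodromy group, inherits such a presentation up to a central extension. Presentations of this shape are familiar for particular groups, for instance mapping class groups \cite{Ge}.

In section 3 we apply the theorem to discriminants.

\begin{definition}
A \emph{generic fibration} of relative dimension $n\ge0$ is a surjective morphism from a smooth projective variety to $\PP^2$ with the following properties. Its set of critical values is an irreducible curve $B$ with only nodes and cusps. Over a smooth point of $B$ there is one critical point, with local form $(u,\,z_0^2+\dots+z_n^2)$. Over a cusp there is one critical point, with local form $(u,\,z_0^3+uz_0+z_1^2+\dots+z_n^2)$.
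\end{definition}

General nets in sufficiently ample linear systems give examples in every dimension. For a curve with nodes and cusps, let $M(B)$ be the $\F_2$-vector space with generators $v_t$, $t\in T$, and relations
$$v_s+v_t+v_{t^{-1}st}=0\qquad\text{for all cusp pairs }(s,t).$$
The group $\pi$ acts on it by $gv_t=v_{gtg^{-1}}$. This space depends only on the curve, yet it obeys the Picard--Lefschetz formula.

\begin{theorem}\label{lattice}
Let $B$ be irreducible, with only nodes and cusps and at least one cusp.
\begin{enumerate}
\item We have $\dim M(B)\le\deg B$, and $M(B)$ has an invariant alternating form such that $tx=x+\la x,v_t\ra v_t$ for all $t\in T$ and $x\in M(B)$.
\item For any generic fibration with discriminant $B$, the span of the vanishing cycles in the mod $2$ homology of the fibre, modulo its radical, is isomorphic to $M(B)$ modulo its radical, as a symplectic $\pi$-module.
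\end{enumerate}
\end{theorem}

In section 4 we turn to finite maps.

\begin{definition}
A \emph{normal generic cover} of degree $N$ with branch curve $B$ is a finite morphism $f:S\to\PP^2$, with $S$ normal and irreducible, which is unramified outside $B$ and whose monodromy takes every meridian to a transposition of $\Sym_N$. It is a \emph{generic cover} if moreover $S$ is smooth and $B$ is irreducible with only nodes and cusps. Two covers are \emph{equivalent} if they are isomorphic over $\PP^2$. They have the \emph{same local type} at $p$ if they become isomorphic over a neighbourhood of $p$ once the unramified sheets are discarded.
\end{definition}

Chisini's conjecture \cite{Ch} says that a generic cover of degree at least $5$ is determined by its branch curve. Kulikov \cite{Ku1} and Nemirovski \cite{Ne} proved this in degree at least $12$, and Kulikov \cite{Ku3} proved it for generic linear projections. Manfredini and Pignatelli \cite{MP} reached the bound $12$ for singularities of type $x^n=y^m$, when the surface and the ramification curve are smooth. Kulikov reached it for normal surfaces over cuspidal curves \cite{Ku2}, for further local types (see \cite{Ku4}), and in higher dimension \cite{Ku5}. These proofs rest on the Hodge index theorem and the Bogomolov--Miyaoka--Yau inequality. We use neither, and we allow any singularities on the curve and on the normal surface.

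The \emph{cubic resolvent} of a cover of degree $4$ is the normal triple cover defined by $\Sym_4\to\Sym_3$. A triple cover is its own resolvent.

\begin{theorem}\label{covers}
Let $f_1,f_2$ be normal generic covers with the same branch curve $B$. Assume that they have the same local type at every singular point of $B$ that is not a node. Then either they are equivalent, or both have degree $3$ or $4$ and their cubic resolvents are equivalent.
\end{theorem}

The hypothesis on local types cannot be dropped, because of the covers of degrees $4t+1$ and $4t+2$ constructed in \cite{MP}. In section 5 we count the generic covers in the exceptional degrees, and we give an exceptional curve of degree $16$ with $66$ cusps. Finally, in section 6 we prove a version of theorem \ref{covers} in every characteristic other than $2$.

Two of our ideas come from earlier work. Treating the diagonal of $\PP^2\times\PP^2$ as a plane in $\PP^5$ is Deligne's device in the theory of connectedness, see \cite{De1,FL}. Reduction modulo $2$ is suggested by Catanese's theorem \cite{Ca} that a generic cover is determined by $B$ together with a square root of a certain line bundle, so that the ambiguity is a sign.

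\section{Relations.}

Let $\Gamma$ be the group defined by the presentation in theorem \ref{main}, and let $\theta:\Gamma\to\pi$ send $[t]$ to $t$. We shall realize $\Gamma$ as the fibre of a local system on a neighbourhood of the diagonal of $U\times U$, and then compare $B$ with a small translate of itself.

For an open set $O\subset\C^3$ we write $O^*=O\setminus\hat B$. If $O$ is simply connected, then $O^*$ is connected and $\pi_1(O^*)$ is generated by its meridians, as one sees by putting a null-homotopy in general position. In particular $\theta$ is onto. For the same reason each $L_p$ is generated by meridians.

Paths are composed from left to right. The presentation makes sense for any base point $x\in U$ and gives a group $\Gamma_x$. A homotopy class of paths $\alpha$ from $x$ to $x'$ induces an isomorphism $\Gamma_x\to\Gamma_{x'}$, written $a\mapsto a^\alpha$, with $[t]^\alpha=[\alpha^{-1}t\alpha]$.

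A \emph{model neighbourhood} is a set $\{\lambda\sigma(u)\}$, where $u$ runs over a Milnor ball at some $p\in\PP^2$, $\sigma$ is a section of $\C^3\setminus\{0\}\to\PP^2$ over this ball, and $\lambda$ runs over a disc in $\C^*$. The complement of $\hat B$ in it has fundamental group $L_p$. We call an open set \emph{small} if it is convex and contained in a model neighbourhood. A non-empty intersection of two small sets is small.

If $O$ is small and $x\in O^*$, there is a unique homomorphism
$$j_O:\pi_1(O^*,x)\to\Gamma_x$$
sending each meridian to the symbol of its image in $\pi_1(U,x)$. Uniqueness holds because meridians generate. For existence it suffices to treat a model neighbourhood. If $p$ is singular, existence is the definition of the local relations. Otherwise $L_p$ is trivial, or infinite cyclic with a single meridian. By uniqueness, the maps $j_O$ are compatible with inclusions of small sets and with change of base point inside $O^*$.

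Let $\mathcal N\subset U\times U$ be the union of the sets $O^*\times O^*$, for $O$ small. It contains the diagonal. Fix a base point $x_0\in U$ with $|x_0|=1$.

\begin{lemma}\label{action}
The group $\pi_1(\mathcal N,(x_0,x_0))$ acts on the right on the set $\Gamma$, with the following properties.
\begin{enumerate}
\item If a loop $(\alpha,\beta)$ sends $a$ to $a'$, then $\theta(a')=\alpha^{-1}\theta(a)\beta$.
\item A diagonal loop $(\alpha,\alpha)$ sends $a$ to $a^\alpha$.
\item Let $O$ be small, let $\gamma$ be a path in $U$ from $x_0$ to $x\in O^*$, and let $m$ be a meridian of $O^*$ based at $x$. Then the loop $(\gamma,\gamma)(x,m)(\gamma,\gamma)^{-1}$ sends $a$ to $a\,[\gamma m\gamma^{-1}]$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $O$ small and $x,y\in O^*$, consider the pairs $(a,c)$, where $a\in\Gamma_x$ and $c$ is a homotopy class of paths from $x$ to $y$ in $O^*$. Let $P_O(x,y)$ be the set of these pairs modulo the identifications
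$$(a\,j_O(\ell),\,c)\sim(a,\,\ell c),\qquad \ell\in\pi_1(O^*,x).$$
For any fixed $c$, the map $a\mapsto(a,c)$ is a bijection $\Gamma_x\to P_O(x,y)$. Define the transport along a path $(\alpha,\beta)$ of $O^*\times O^*$ by
$$(a,c)\longmapsto(a^\alpha,\ \alpha^{-1}c\beta).$$
This respects the identifications, and makes $P_O$ a local system of sets on $O^*\times O^*$.

An inclusion $O'\subset O$ of small sets induces an isomorphism from $P_{O'}$ to the restriction of $P_O$, and these isomorphisms are transitive. The intersection of $O_1^*\times O_1^*$ and $O_2^*\times O_2^*$ is $(O_1\cap O_2)^*\times(O_1\cap O_2)^*$. Hence the $P_O$ glue to a local system $P$ on $\mathcal N$.

Taking $c$ constant identifies $P(x,x)$ with $\Gamma_x$, and the monodromy of $P$ is the required action. The map $(a,c)\mapsto\theta(a)c$, with values in the homotopy classes of paths of $U$, is well defined and turns the transport into $h\mapsto\alpha^{-1}h\beta$. This gives (1). Property (2) is clear from the formula for the transport. For (3), the loop $(x,m)$ sends $(a,1)$ to $(a,m)\sim(a[m],1)$.
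\end{proof}

The only global input is Zariski's theorem \cite{Za2,HL}: if $D\subset\PP^r$ is a hypersurface, then $\pi_1(E\setminus D)\to\pi_1(\PP^r\setminus D)$ is an isomorphism for all planes $E$ in a non-empty Zariski open subset of the Grassmannian. We use it through the following form of the product theorem of Oka and Sakamoto \cite{OS}.

Let $A=\{x\in\C^3:\frac12<|x|<2\}$, and for $g\in GL_3(\C)$ put
$$W_g=\{x\in A:F(x)F(gx)\neq0\}.$$

\begin{lemma}\label{product}
For $g$ in a non-empty Zariski open subset of $GL_3(\C)$, the map $W_g\to U\times U$, $x\mapsto(x,gx)$, is an isomorphism on fundamental groups.
\end{lemma}

\begin{proof}
Apply Zariski's theorem to $D=\{F(x)F(y)=0\}\subset\PP^5$. The planes $E_g=\{y=gx\}$ form an open subset of the Grassmannian. The space $U\times U$ is a $\C^*$-bundle over $\PP^5\setminus D$, and its restriction to $E_g\setminus D$ is homotopy equivalent to $W_g$. The fundamental group of the fibre injects in that of both total spaces, since $F(x)F(y)$ has non-zero degree on a fibre. We conclude by the five lemma.
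\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
We first make some choices. Take finitely many loops $\alpha_k$ in $A^*$ that generate $\pi$. For each component $B_i$ of $B$, take a small ball $O_i\subset A$ centred at a smooth point $b_i$ of $\hat B$ lying over $B_i$, and a strictly smaller concentric ball $O_i'$. Take also a path $\gamma_i$ in $A^*$ from $x_0$ to a point $x_i\in O_i'^*$.

Now choose $g$ as in lemma \ref{product}, such that $\hat B$ and $g^{-1}\hat B$ have no common component, and so close to the identity that the following conditions hold.
\begin{itemize}
\item[(a)] For each $x\in A$, some small ball contains $x$ and $gx$.
\item[(b)] For each point $x$ of one of the paths $\alpha_k,\gamma_i$, the segment from $x$ to $gx$ misses $\hat B$.
\item[(c)] We have $gO_i'\subset O_i$ and $g^{-1}b_i\in O_i'$ for all $i$.
\end{itemize}
Conditions (a) and (b) can be achieved by compactness. By (a), the map $x\mapsto(x,gx)$ sends $W_g$ into $\mathcal N$. Move the base point along the segment from $(x_0,gx_0)$ to $(x_0,x_0)$, and let
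$$H\subset\pi_1(\mathcal N,(x_0,x_0))$$
be the image of $\pi_1(W_g)$. By lemma \ref{product}, the map $H\to\pi\times\pi$ is bijective.

By (a) and (b), the paths $(\alpha_k,g\alpha_k)$ and $(\gamma_i,g\gamma_i)$ can be deformed inside $\mathcal N$, along segments, to $(\alpha_k,\alpha_k)$ and $(\gamma_i,\gamma_i)$. In particular \emph{$H$ contains all the diagonal loops}.

By (c), the hypersurface $g^{-1}\hat B_i$ meets $O_i'$. Let $m$ be a meridian of it in $O_i'\cap W_g$, based at $x_i$, whose disc misses $\hat B$. Then $m$ is null-homotopic in $O_i^*$, while $gm$ is a meridian of $\hat B_i$ in $O_i^*$. So the element of $H$ defined by $\gamma_im\gamma_i^{-1}$ is of the kind described in lemma \ref{action}(3). It acts on $\Gamma$ as right multiplication by $[t_i]$, for some meridian $t_i$ of $B_i$. Conjugating it by diagonal loops, we obtain right multiplication by $[t]$ for every $t\in T$. Therefore \emph{$H$ is transitive on $\Gamma$}.

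Let $a\in\ker\theta$. Choose $w\in H$ that sends $1$ to $a$, and let $(\alpha,\beta)$ be its image in $\pi\times\pi$. By lemma \ref{action}(1) we have $\alpha=\beta$. Thus $w$ and the diagonal loop $(\alpha,\alpha)$ are elements of $H$ with the same image in $\pi\times\pi$, and so they are equal. By lemma \ref{action}(2), $a=1^\alpha=1$.
\end{proof}

\begin{proof}[Proof of corollary \ref{cuspidal}]
We must deduce all local relations from the listed ones. At a node this is clear, since $a$ and $b$ are the only meridians of $L_p$.

At a cusp put $\phi(m)=[\iota m]$ and $c=b^{-1}ab$. Conjugation by $ab$ sends $(a,b)$ to $(b,c)$, and conjugation by $aba$ sends $(a,b)$ to $(b,a)$. The relations of the pairs $(a,b)$ and $(b,c)$ read
$$\phi(a)\phi(b)=\phi(b)\phi(c)=\phi(c)\phi(a).$$
So $\phi(a)$ and $\phi(b)$ satisfy the braid relation, and there is a homomorphism $h$ on $L_p$ that agrees with $\phi$ on $a$ and $b$.

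Consider the set of $l\in L_p$ such that $h$ and $\phi$ agree on $lal^{-1}$ and $lbl^{-1}$. It is stable under right multiplication by $ab$ (by the listed relations), by $aba$, and by the centre. Since $ab$ and $aba$ generate $L_p$ and have finite order modulo the centre, this set is $L_p$. Hence $h=\phi$ on all meridians.
\end{proof}

\begin{corollary}\label{quotients}
Let $\rho:\pi\to G$ be a surjective homomorphism.
\begin{enumerate}
\item The group $\tilde G$ presented by the set $\rho(T)$ and the images of the local relations is a central extension of $G$.
\item If all the groups $\rho\iota(L_p)$ are abelian, then $G$ is abelian. In particular $\pi$ is abelian when $B$ is nodal.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) By theorem \ref{main}, $t\mapsto[\rho(t)]$ extends to a surjection $\tilde\rho:\pi\to\tilde G$ lifting $\rho$. If $\rho(g)=1$, then $\tilde\rho(g)$ conjugates $[\rho(t)]$ to $[\rho(gtg^{-1})]=[\rho(t)]$.

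(2) Send $t$ to the basis element $\rho(t)$ of the free abelian group on the set $G$. Meridians of one local branch are conjugate in $L_p$, so they have the same image. The abelianization of $L_p$ is free on the branches, so the local relations are respected. We get a homomorphism from $\pi$ to an abelian group, whence $\rho(gtg^{-1})=\rho(t)$ for all $g$ and $t$.
\end{proof}

\section{Vanishing cycles.}

In this section all modules are over $\F_2$. A cocycle is a map $z$ with $z(gh)=z(g)+gz(h)$. Theorem \ref{main} is used through the following identity.

\begin{lemma}\label{identity}
Let $V$ and $X$ be $\pi$-modules. For $t\in T$, let $v_t\in V$ and $\lambda_t\in X^*$ satisfy $v_{gtg^{-1}}=gv_t$ and $\lambda_{gtg^{-1}}(gx)=\lambda_t(x)$. Put
$$z_x(t)=\lambda_t(x)v_t .$$
Assume that, for every $x\in X$ and every local homomorphism $\iota$ at a singular point other than a node, the function $m\mapsto z_x(\iota m)$ on the meridians extends to a cocycle of $L_p$. Then
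$$\lambda_s(x)\,(t-1)v_s=\lambda_t\big((s-1)x\big)\,v_t\qquad\text{for all } s,t\in T,\ x\in X.$$
\end{lemma}

\begin{proof}
Consider the function $t\mapsto(z_x(t),t)\in V\rtimes\pi$. For a node pair $(s,t)$ we have $sv_t=v_t$ and $tv_s=v_s$, so the images of $s$ and $t$ commute. The other local relations hold by assumption. By theorem \ref{main}, $z_x$ extends to a cocycle of $\pi$. Using the equivariance and then the cocycle rule, we get
$$z_{sx}(t)=s\,z_x(s^{-1}ts)=z_x(t)+(t-1)z_x(s),$$
which is the assertion.
\end{proof}

\begin{definition}
A \emph{Picard--Lefschetz module} is a finite-dimensional $\pi$-module $V$ with a non-degenerate invariant symmetric form, on which each $t\in T$ acts by $x\mapsto x+\la x,v_t\ra v_t$ for some $v_t\ne0$. Its \emph{heart} $\bar V$ is the span of the $v_t$, modulo the radical of the form on this span.
\end{definition}

The transformation determines $v_t$, so that $v_{gtg^{-1}}=gv_t$.

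\begin{proposition}\label{compare}
Let $V,V'$ be Picard--Lefschetz modules on an arbitrary reduced curve. Assume that, for every local homomorphism $\iota$ at a singular point other than a node, each linear relation between the vectors $v_{\iota m}$ also holds between the $v'_{\iota m}$. Then
$$\la v_s,v_t\ra=\la v_s',v_t'\ra\qquad\text{for all }s,t\in T,$$
and $\bar V\cong\bar V'$ as $\pi$-modules.
\end{proposition}

\begin{proof}
Fix $\iota$ and omit it from the notation. Let $E\subset V$ be the span of the local vectors $v_m$. By assumption there is a linear map $h:E\to V'$ with $h(v_m)=v_m'$, and it is $L_p$-equivariant. For $x\in V$ the cocycle $l\mapsto(l-1)x$ of $L_p$ takes values in $E$, because meridians generate $L_p$. Its composition with $h$ is a cocycle with value $\la x,v_m\ra v_m'$ on $m$.

So lemma \ref{identity} applies to the vectors $v_t'$ and the forms $\lambda_t=\la\,\cdot\,,v_t\ra$ on $X=V$. Choosing $x$ with $\lambda_s(x)=1$, we obtain $\la v_s',v_t'\ra v_t'=\la v_s,v_t\ra v_t'$. Finally, each heart is the quotient of the vector space with basis $T$ by the radical of this common Gram matrix.
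\end{proof}

\begin{proof}[Proof of theorem \ref{lattice}]
(1) Write $M=M(B)$ and assume $M\ne0$. The $v_t$ form one orbit and span $M$, so they are all non-zero. We apply lemma \ref{identity} with $V=M$, $X=M^*$ and $\lambda_t(\xi)=\xi(v_t)$.

To check the hypothesis at a cusp, let $E$ be the symplectic plane with basis $u_a,u_b$, on which $a$ and $b$ act by the transvections in $u_a$ and $u_b$. Every meridian $m$ of $L_p$ acts by the transvection in some vector $u_m$. The defining relations of $M$ for the cusp pairs $(\iota a,\iota b)$ and $(\iota b,\iota a)$ show that the linear map $h:E\to M$, with $h(u_a)=v_{\iota a}$ and $h(u_b)=v_{\iota b}$, is equivariant. So $h(u_m)=v_{\iota m}$ for all $m$. Given $\xi\in M^*$, write $\xi\circ h=\la y,\cdot\,\ra$ with $y\in E$. Then
$$\xi(v_{\iota m})v_{\iota m}=(\iota m-1)h(y),$$
which is a coboundary.

Taking $\xi(v_s)=1$ in the lemma, we find $(t-1)v_s\in\F_2v_t$. Hence
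$$tx=x+\mu_t(x)v_t$$
for an equivariant family of linear forms $\mu_t$. By the Zariski--van Kampen theorem, $\pi$ is generated by $\deg B$ meridians. The span of their vectors is stable under $\pi$, so it is $M$. This proves the bound on the dimension.

If $(s,t)$ is a cusp pair, then so is $(t,s)$. Thus $s^{-1}v_t=v_s+v_t$, and $\mu_s(v_t)=1$. It follows that $\mu_{t^{-1}st}=\mu_s\circ t=\mu_s+\mu_t$. So the $\mu_t$ satisfy the defining relations of $M$, and $\la x,v_t\ra=\mu_t(x)$ defines an invariant bilinear form, with $\la v_t,v_t\ra=0$. Invariance under $t$ reads
$$\la x,v_t\ra\,\big(\la v_t,y\ra+\la y,v_t\ra\big)=0.$$
Since $\mu_t\neq0$, the form is symmetric. It is alternating because the generators are isotropic.

(2) Let $V=H_n(\text{fibre},\F_2)$. By the Picard--Lefschetz formula, $t$ acts by $x\mapsto x+\la x,\delta_t\ra\delta_t$, where $\delta_t$ is the vanishing cycle. For a cusp pair $\la\delta_s,\delta_t\ra=1$. Hence all the $\delta_t$ are non-zero, and $\delta_{t^{-1}st}=\delta_s+\delta_t$. So $v_t\mapsto\delta_t$ defines an equivariant map from $M$ onto the span of the vanishing cycles. It preserves the forms, because on both sides the product of the $s$-th and $t$-th vectors is read from the action of $t-1$ on the $s$-th one. A surjection that preserves the forms is an isomorphism modulo radicals.
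\end{proof}

\section{Chisini's conjecture.}

Let $f$ be a normal generic cover of degree $N$. Its monodromy $\rho:\pi\to\Sym_N$ determines it, and is onto because a transitive group generated by transpositions is symmetric. The permutation module $V=\F_2^N$, with the standard form, is a Picard--Lefschetz module: if $\rho(t)=(a\,b)$, then $v_t=e_a+e_b$. Its heart is the space of vectors of even weight, modulo $(1,\dots,1)$ when $N$ is even.

\begin{lemma}\label{hearts}
If the hearts of two normal generic covers with the same branch curve are isomorphic as $\pi$-modules, then either the covers are equivalent, or both have degree $3$ or $4$ and their cubic resolvents are equivalent.
\end{lemma}

\begin{proof}
The image of $\Sym_N$ in $GL(\bar V)$ is trivial for $N=2$, and is the quotient $\Sym_3$ for $N=3,4$. For $N\geq5$ it is $\Sym_N$, since the alternating group is simple and acts non-trivially. An isomorphism of hearts identifies the two images, compatibly with the maps from $\pi$.

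If the images are trivial, both covers are the double plane branched over $B$. If they are $\Sym_3$, the resolvents are equivalent, since all automorphisms of $\Sym_3$ are inner. Otherwise the two degrees are equal, and $\rho_2=\sigma\circ\rho_1$ for an automorphism $\sigma$ of $\Sym_N$ that preserves the transpositions. Such an automorphism is inner.
\end{proof}

\begin{proof}[Proof of theorem \ref{covers}]
Let $p$ be a singular point that is not a node. The local isomorphism gives an $L_p$-equivariant bijection between the sheets of $f_1$ and of $f_2$ that are moved by $L_p$. It carries the vector of each local meridian for $f_1$ to the vector of the same meridian for $f_2$. So proposition \ref{compare} applies, and we conclude by lemma \ref{hearts}.
\end{proof}

A normal generic cover of a curve with nodes and cusps has smooth total space exactly when $\rho(s)\neq\rho(t)$ for all node pairs and cusp pairs $(s,t)$. At a cusp this determines the local type, and we obtain Chisini's statement.

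\begin{corollary}
A generic cover of degree at least $5$ is the only generic cover with its branch curve.
\end{corollary}

\begin{remark}
For singularities of type $x^n=y^m$, with smooth surface and smooth ramification curve, the local types are determined by $B$, see \cite[section 3]{MP}. So the bound $12$ of \cite{MP} becomes $5$. In the terminology of \cite{Ku4}, theorem \ref{covers} is a Chisini theorem with constant $5$ for all simply branched covers. By Zariski's theorem on plane sections, the corollary also holds for the covers of $\PP^n$ considered in \cite{Ku5}.
\end{remark}

\section{Low degrees and a counterexample.}

The coincidences left open by theorem \ref{covers} come from Recillas' correspondence \cite{Re} between quadruple covers and unramified double covers of triple covers. Covers of degree at most $4$ over cuspidal curves were also studied in \cite{Ku2}.

\begin{proposition}\label{count}
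Suppose that $B$ is the branch curve of a generic cover of degree $3$ or $4$, with cubic resolvent $Y\to\PP^2$. Then the number of generic covers with branch curve $B$ is the order of $H^1(Y,\F_2)$.
\end{proposition}

\begin{proof}
By theorem \ref{covers}, all these covers have degree $3$ or $4$ and resolvent $Y$. Let $\pi_0=\pi_1(\PP^2\setminus B)$, let $\sigma:\pi_0\to\Sym_3$ be the monodromy of $Y$, and let $E\subset\F_2^3$ be the plane of even vectors. We have $\Sym_4=E\rtimes\Sym_3$, and the transpositions over a transposition $\tau$ are the pairs $(e,\tau)$ with $e\in(\tau-1)E$.

So the lifts of $\sigma$ that take meridians to transpositions, up to conjugation by $E$, form the subspace $H\subset H^1(\pi_0,E)$ of the classes of cocycles with $z(t)\in(t-1)E$ for all meridians $t$. Since $E$ is irreducible, the non-zero classes correspond bijectively to the normal generic covers of degree $4$ with resolvent $Y$.

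For a cusp pair, $\sigma(s)\ne\sigma(t)$, so the lifted transpositions generate a copy of $\Sym_3$. The cover is then smooth over the cusp, and the class vanishes on the local group. For a node pair, $\sigma(s)=\sigma(t)$. The cover is smooth over the node exactly when $z(s)\neq z(t)$, that is, when the class does not vanish on the local group.

Let $H_0\subset H$ consist of the classes that vanish on all local groups. If $B$ has nodes, then $Y$ is singular and the generic covers form one coset of $H_0$. If $B$ has no nodes, they correspond to the elements of $H=H_0$, where $0$ stands for $Y$ itself.

Finally, $\F_2^3=\F_2\oplus E$, and the trivial summand has no non-zero class vanishing on the meridians. By Shapiro's lemma, $H_0$ is the group of unramified double covers of the preimage of $\PP^2\setminus B$ in $Y$ that are trivial near each point of $Y$. This group is $H^1(Y,\F_2)$.
\end{proof}

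For the sextic with nine cusps, $Y$ is a ruled surface over an elliptic curve, and we recover the four covers of Chisini and Catanese \cite{Ca}. The next curve is not a pull-back of this sextic by a self-map of the plane, since its degree is not a multiple of $6$.

\begin{proposition}\label{reye}
There is an irreducible curve of degree $16$, with $66$ cusps and no other singular point, which is the branch curve of a generic cover of degree $4$ and of a generic cover of degree $3$.
\end{proposition}

\begin{proof}
Let $\Pi=\OO\oplus\Omega^1(1)\subset\OO^{\oplus4}$, a bundle of rank $3$ on $\PP^2$. Four quadratic forms on $\C^4$ define a map $w:S^2\Pi\to\OO^{\oplus4}$. The maps obtained in this way generate the bundle of homomorphisms. So a general $w$ is transverse to the stratification of this bundle by $(GL_3\times GL_4)$-orbits, and misses the strata of codimension at least $3$. In particular $w$ is onto, and its kernel $K$ is a family of pencils of conics in the planes of lines of $\Pi^*$.

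By the classification of pencils of conics, the base scheme of each pencil is curvilinear, of type $(1,1,1,1)$, $(2,1,1)$, $(3,1)$ or $(2,2)$. A pencil of type $(2,2)$ contains a double line $v^2$, with $0\ne v\in\C^4$. Then $v$ is a common zero of the four quadratic forms, which is impossible for general forms.

The base schemes form a quadruple cover $f:S\to\PP^2$. The family of all pencils is a versal deformation of each base scheme. By transversality, the local forms of $f$ at its ramification points are $z^2=u$ and $z^3+uz+v=0$, with $u,v$ coordinates. So $S$ is smooth and the branch curve $B$ has only cusps; in particular $B$ is irreducible.

We have $\det\Pi=\OO(-1)$ and $\det K=\OO(-4)$. The Koszul resolution of $\OO_S$ gives
$$f_*\OO_S/\OO=\det K\otimes\det\Pi^*\otimes\Pi^*=\OO(-3)\oplus\Omega^1(-1).$$
This bundle has no sections, so $S$ is connected. It has degree $-8$, so $\deg B=16$. Moreover $\chi(\OO_S)=2$. For a generic cover of degree $N$ whose branch curve has degree $2d$, genus $g$ and $c$ cusps, one has (see \cite[section 3]{MP})
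$$\chi(\OO_S)=N+\tfrac1{12}(3g-3-9d-c).$$
Here $N=4$, $d=8$ and $g=105-c$, so $c=66$. Since there are no nodes, the cubic resolvent is a generic cover too.
\end{proof}

The triple plane in this example comes from the Reye congruence of the four quadrics, and appears in \cite{FPV}. The example also shows that theorem \ref{lattice}(2) fails with rational coefficients: the vanishing cycles of the two covers span spaces of dimensions $2$ and $3$.

\section{Odd characteristic.}

The proof of theorem \ref{main} is topological, but the part of it needed for covers has a cohomological substitute. Let $k$ be an algebraically closed field of characteristic different from $2$. In the definition of a normal generic cover over $k$, we ask that the inertia group of each component of $B$ be generated by a transposition. Local types are taken in the \'etale topology. By purity and the simple connectedness of $\PP^2$, the monodromy group is still $\Sym_N$, and lemma \ref{hearts} holds with the \'etale fundamental group in place of $\pi$.

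\begin{theorem}\label{odd}
Let $f_1,f_2$ be normal generic covers over $k$, of degrees at least $3$, with the same branch curve $B$ and the same local type at every singular point of $B$. Then either they are equivalent, or both have degree $3$ or $4$ and their cubic resolvents are equivalent.
\end{theorem}

Let $j:U_0=\PP^2\setminus B\to\PP^2$ be the inclusion. We use the K\"unneth formulas for cohomology and for direct images \cite{De2}. We also use Artin's theorem in the following form \cite[section 4.1]{BBD}: the direct image of a perverse sheaf under an affine open immersion is perverse, and a perverse sheaf on an affine variety has no cohomology with compact support in negative degrees.

\begin{lemma}\label{vanishing}
If $V_1,V_2$ are local systems of finite $\F_2$-vector spaces on $U_0$ with no non-zero global sections, then $H^1(\PP^2,j_*V_1\otimes j_*V_2)=0$.
\end{lemma}

\begin{proof}
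Let $u:X\to\PP^5$ be the inclusion of the open set $\{F(x)F(y)\neq0\}$. It is a $\mathbb G_m$-bundle over $U_0\times U_0$, and we denote by $\mathcal V$ the pull-back of $V_1\boxtimes V_2$. By the K\"unneth formula, $V_1\boxtimes V_2$ has no cohomology in degrees $0$ and $1$. By the Leray spectral sequence, $H^1(X,\mathcal V)=0$.

Put $K=Ru_*\mathcal V$, so that $K[5]$ is perverse, and let $\Delta$ be the plane $\{x=y\}$. The complement of $\Delta$ is a union of three affine open sets. By Artin's theorem and Mayer--Vietoris, $H^i_c(\PP^5\setminus\Delta,K)=0$ for $i<3$. Therefore $H^1(\Delta,K)$ is a quotient of $H^1(\PP^5,K)=H^1(X,\mathcal V)=0$. Its subspace $H^1(\Delta,u_*\mathcal V)$ vanishes too.

Near $\Delta$, the projection to $\PP^2\times\PP^2$ is a smooth morphism. By smooth base change and the K\"unneth formula, the restriction of $u_*\mathcal V$ to $\Delta$ is $j_*V_1\otimes j_*V_2$.
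\end{proof}

\begin{proof}[Proof of theorem \ref{odd}]
Let $V_i=\F_2^{N_i}/\la(1,\dots,1)\ra$, where $N_i=\deg f_i$. It has no non-zero invariants, since $N_i\ge3$. Define a sheaf $Q$, supported on $B$, by
$$0\to j_*V_1\otimes j_*V_2\to j_*(V_1\otimes V_2)\to Q\to0 .$$
On an \'etale neighbourhood of each point of $B$ there is an isomorphism $h$ between the ramified parts of the two covers. This is the hypothesis at singular points, and Abhyankar's lemma at smooth points. The graph of $h$ defines a local section $\tau_h=\sum_a e_a\otimes e_{h(a)}$ of $j_*(V_1\otimes V_2)$.

At a smooth point of $B$, the local monodromy is generated by an element $t$ acting as transpositions $(a\,b)$ and $(a'\,b')$. There we have
$$\tau_h\equiv e_a\otimes e_{a'}+e_b\otimes e_{b'}\pmod{V_1^t\otimes V_2^t}$$
for every $h$, because exchanging $a'$ and $b'$ adds the element $(e_a+e_b)\otimes(e_{a'}+e_{b'})$ of $V_1^t\otimes V_2^t$. So the images of the $\tau_h$ in $Q$ agree away from the singular points. Choosing one $h$ at each singular point, we glue them to a global section of $Q$. This section is non-zero: the operator $(t-1)\otimes1$ kills $V_1^t\otimes V_2^t$, but sends $\tau_h$ to $(e_a+e_b)\otimes(e_{a'}+e_{b'})\neq0$.

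By lemma \ref{vanishing} the section lifts to a non-zero invariant of $V_1\otimes V_2$, that is, to a non-zero homomorphism $V_1^*\to V_2$. Its image has no invariants, so it has a non-trivial composition factor. The only non-trivial composition factor of $\F_2^{N_i}$ is its heart. Hence the two hearts are isomorphic, and lemma \ref{hearts} concludes the proof.
\end{proof}

\begin{remark}
Suppose that $k$ has characteristic at least $5$, that $B$ has only nodes and cusps, and that the surfaces are smooth. A point of local degree $m$ lies over a point of multiplicity at least $m-1$, so the local degrees are at most $3$. Over a node, Abhyankar's lemma and smoothness leave only two double covers, one for each branch. Over a cusp, smoothness leaves only a triple cover. It is unique, because its Galois closure is an \'etale cyclic cover of the punctured $A_2$ singularity $w^2=F$. Thus the local types agree, and Chisini's conjecture holds over $k$. (If one of the covers has degree $2$, then $B$ is smooth and \cite{Fu} applies.)
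\end{remark}

\end{document}
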